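\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\def\Oc{{\mathcal O}}
\def\P{{\mathbb P}}
\def\rank{\operatorname{rank}}
\def\tr{\operatorname{tr}}

\begin{document}
\title{Globally Generated Vector Bundles on $\P^n$ with Middle Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a globally generated vector bundle $E$ on $\P^n$ with
$H^q_*(E)\ne0$, where $1\le q\le n-2$, has
$c_1\ge\kappa\,n^{1/25}\min(q,n-q)$ for an absolute constant $\kappa>0$.
Middle cohomology therefore forces $c_1$ to grow faster than linearly in $n$.
For small generic splitting types the bound is quadratic. The known
classifications concern $c_1\le5$, and the conjecture of Anghel, Coand\u a
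and Manolache concerns $c_1<n$. The proof combines Gao Chen's numerical
criterion for the $J$-equation with an estimate for the singular locus of the
Grauert--M\"ulich subsheaves.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\mathbb C$ and follow the notation of \cite{OSS}. We put
$H^q_*(E)=\bigoplus_kH^q(E(k))$, and say that $E$ \emph{splits} if it is a
direct sum of line bundles. The splitting type of $E$ on a general line is
written $a_1(E)\ge\dots\ge a_r(E)$.

Globally generated bundles on $\P^n$ have been classified for $c_1\le2$ in
\cite{SU}, for $c_1=3$ in \cite{AM} and \cite{SU2}, for $c_1=4$ in
\cite{ACM}, and for $c_1=5$ in \cite{ACM5}. In these lists, once $n$ is large,
$H^q_*(E)=0$ for $1\le q\le n-2$. This vanishing is what carries the
classification of Anghel and Manolache from $\P^5$ to all higher dimensions.
It raises a general question: how large must $c_1$ be for $H^q_*(E)$ to be
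nonzero?

Griffiths' vanishing theorem gives $c_1>n/2$ (see {\bf B} below).
Conjecture 0.3 of \cite{ACM}, which lists the expected bundles with $c_1<n$,
would give $c_1\ge n$ for $2\le q\le n-3$. However, the basic example
$\Omega^q(q+1)$ has $c_1=\binom{n-1}{q}$. There is a similar gap for ranks of
syzygies, between the linear bound of Evans and Griffith \cite{EG} and the
binomial bound conjectured by Buchsbaum, Eisenbud and Horrocks
\cite[Problem 24]{Ha}. We know of no lower bound for $c_1$ in the literature
that grows faster than linearly in $n$. We prove such a bound, with no
hypothesis on the rank or on stability.

\begin{theorem}
There is an absolute constant $\kappa>0$ for which the following holds. Let
$E$ be a globally generated vector bundle on $\P^n$, let $1\le q\le n-2$, and
put $\bar q=\min(q,n-q)$.

\emph{(i)} If $H^q_*(E)\ne0$, then
$$c_1(E)\ \ge\ \kappa\, n^{1/25}\,\bar q .$$

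\emph{(ii)} Let $0\to E'^\vee\to V\otimes\Oc\to E\to0$ be exact, with $V$ a
finite-dimensional vector space, and let $w\ge\max(1,a_1(E),a_1(E'))$. If
$H^q_*(E)\ne0$, then
$$\bar q\ <\ 34\bigl(w+\sqrt{c_1(E)}\,\bigr).$$

\emph{(iii)} If $\rank E\le\kappa\,n^{1/25}$ and
$c_1(E)\le\kappa\,n^{26/25}$, then $E$ splits.
\end{theorem}

In particular, fix any $C$ and any $\varepsilon>0$. For large $n$, every
globally generated bundle on $\P^n$ with $c_1\le Cn$ has $H^q_*(E)=0$ for
$\varepsilon n\le q\le(1-\varepsilon)n$. Part (ii) also gives a quadratic
bound for syzygies. It involves only three consecutive terms of a resolution,
and no bound on the regularity.

\begin{corollary}
Let $F_\bullet$ be the minimal free resolution of a nonzero graded
$\mathbb C[x_0,\dots,x_n]$-module of finite length. Assume that the degrees of
the generators of $F_q,F_{q+1},F_{q+2}$ lie in an interval of length $w$,
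where $1\le w\le\bar q/68$. Then the map $F_{q+1}\to F_q$ has rank greater
than $\bar q^{\,2}/(68^2w)$.
\end{corollary}

The Theorem is not a classification. It gives nothing new for $q$ close to $1$
or to $n-2$, so it does not imply the conjecture of \cite{ACM}. Some
restriction on $q$ is needed for a superlinear bound, since $\Omega^1(2)$ has
$c_1=n-1$. We have not optimized the exponent $1/25$.

The proof starts from the fact that the generic splitting type bounds the
Segre numbers (Section 2). If the splitting type is small, these bounds allow
us to apply Chen's theorem on $\P(E)$. It provides a K\"ahler metric for which
the Bochner formula gives the vanishing (Section 3). Large degrees in the
splitting type turn out to come from a split subbundle on a linear subspace of
small codimension (Section 4). They can therefore be removed without changing
the intermediate cohomology (Section 5).

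\section{Preliminaries}

Let $H$ be the hyperplane class. Characteristic classes on $\P^n$ are regarded
as integers. For a partition $\lambda$, we denote by $s_\lambda(E)$ the Schur
polynomial of the Chern roots of $E$. Thus $s_{(1^k)}=c_k$, while
$s_k:=s_{(k)}$ is the complete symmetric function $h_k$ of the roots, and
$s_k=0$ for $k<0$. Projective bundles parametrize quotients.

Two bundles $E,E'$ are called \emph{complementary} if there is an exact
sequence $0\to E'^\vee\to V\otimes\Oc\to E\to0$. For $V=H^0(E)$, the bundle
$E'$ is the bundle $P(E)$ of \cite{ACM}. The relation is symmetric, both
bundles are globally generated, and $s_k(E')=c_k(E)$. Serre duality gives
\begin{equation}\label{dual}
H^q(E(k))\cong H^{n-1-q}(E'(-k-n-1))^\vee,\qquad 1\le q\le n-2 .
\end{equation}

The following known results will be used.

\begin{itemize}
\item[\bf A.] (Serre, cf.\ \cite[I, \S4.3]{OSS}) A globally generated bundle
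of rank $r>n$ on $\P^n$ has a trivial subbundle of rank $r-n$.

\item[\bf B.] (Griffiths, cf.\ \cite[7.3.1]{La}) If $E$ is globally generated
on $\P^n$, then $H^q(E(k))=0$ for $q\ge1$ and $k\ge c_1-n$. Applying this to
$E$ and $E'$ in \eqref{dual}, we see that $H^q_*(E)\ne0$ with $1\le q\le n-2$
implies $2c_1\ge n+1$.

\item[\bf C.] (\cite{FL}) If $F$ is a globally generated bundle on a
projective variety, then $s_\lambda(F)$ has nonnegative degree on every
subvariety of dimension $|\lambda|$. If $F$ is ample and $\lambda$ has at most
$\rank F$ parts, the degree is positive.

\item[\bf D.] (\cite{JLP}) Let $\pi$ be the projection of the Grassmann bundle
of rank $j$ quotients of a rank $r$ bundle $E$, and let $R$ be the universal
quotient. If $\nu$ has at most $j$ parts, then
$\pi_*s_{(\nu_1+r-j,\dots,\nu_j+r-j)}(R)=s_\nu(E)$.

\item[\bf E.] (Grauert--M\"ulich--Spindler, cf.\ \cite[II, 2.1.4]{OSS}) Let
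$E$ have generic splitting type $(a_1,\dots,a_r)$. Call $j$ a \emph{break} if
$1\le j<r$ and $a_j-a_{j+1}\ge2$. For each break $j$ there is a saturated
subsheaf $G_j\subset E$ whose restriction to a general line is the subbundle
$\bigoplus_{i\le j}\Oc(a_i)$. These subsheaves are nested. We put $G_0=0$ and
$G_r=E$.

\item[\bf F.] (Coand\u a--Trautmann \cite{CT}) Let $W$ be a bundle on $\P^m$
and let $\Pi$ be a plane. If
$\sum_{i>0}h^1((W\otimes W^\vee)|_\Pi(-i))<m-2$, then $W|_\Pi$ splits. By
Horrocks' theorem \cite[I, 2.3.2]{OSS}, a bundle splits as soon as its
restriction to a plane does.

\item[\bf G.] (Chen \cite{Ch}) Let $Y$ be a compact K\"ahler manifold of
dimension $N$, let $\chi$ be a K\"ahler form and $\theta$ a K\"ahler class,
and let $c>\delta>0$. Assume that
$$p\,[\chi]\,\theta^{p-1}\cdot W\le(c-\delta)\,\theta^p\cdot W$$
for all irreducible subvarieties $W$ of dimension $p$, $1\le p\le N$. Then
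$\theta$ contains a K\"ahler form $\omega$ with $\tr_\omega\chi<c$ everywhere.

Indeed, Chen solves $\tr_\omega\chi+f\chi^N/\omega^N=c$ (Theorem 1.11 of the
arXiv version, with $\epsilon=\delta/N$). One takes for $f$ the positive
constant determined by integration. A numerical criterion of this kind was
conjectured in \cite{LS}.

\item[\bf H.] (Bochner--Kodaira--Nakano, cf.\ \cite[Ch.\ VII]{De}) Let $L$ be
a line bundle on a compact K\"ahler manifold $(Y,\omega)$ of dimension $N$.
Assume that $c_1(L)$ is represented by a real $(1,1)$-form such that, at every
point, any $N-q$ of its eigenvalues with respect to $\omega$ have positive
sum. Then $H^{N-q}(K_Y\otimes L)=0$, that is, $H^q(L^{-1})=0$.
\end{itemize}

We also need two estimates. The first is classical (cf.\ \cite{EF}).

\begin{lem}\label{sections}
If $F$ is a torsion-free sheaf on $\P^k$ with generic splitting type $(a_i)$,
then $h^0(F)\le\sum_ih^0(\Oc_{\P^k}(a_i))$.
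\end{lem}

\begin{proof}
Filter $H^0(F)$ by the order of vanishing along a general line $\ell$. The
$m$-th quotient embeds in $H^0(F|_\ell\otimes S^m((k-1)\Oc_\ell(-1)))$. For
$\bigoplus\Oc(a_i)$ all these embeddings are isomorphisms.
\end{proof}

\begin{lem}\label{segre}
Let $E$ be globally generated on $\P^n$, with generic splitting type
$(a_1,\dots,a_r)$, and let $j$ be $0$ or a break. There are integers
$g_0,\dots,g_j$, with $g_0=1$ and $g_1=-(a_1+\dots+a_j)$ if $j\ge1$, such that
the numbers
$$\sigma^{(j)}_k=\sum_{p=0}^jg_p\,s_{k-p}(E)$$
satisfy, for all $k\le n$ and all real $\rho>a_{j+1}$,
$$0\le\sigma_k^{(j)}\le h_k(a_{j+1},\dots,a_r)
\le\rho^k\prod_{i>j}(1-a_i/\rho)^{-1}.$$
\end{lem}

\begin{proof}
The sheaf $G_j$ is a subbundle of $E$ on an open set $U$ whose complement has
codimension at least $2$. Resolve the corresponding rational section of the
Grassmann bundle. We get a birational morphism $\pi:X\to\P^n$, an isomorphism
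over $U$, with $X$ smooth and projective. On $X$ there is an exact sequence of
bundles
$$0\to G\to\pi^*E\to Q\to0,\qquad G|_U=G_j|_U .$$
Put $g_p=(-1)^pc_p(G)\cdot H^{n-p}$. Then $g_0,g_1$ are as stated, and
$\sigma_k^{(j)}=s_k(Q)\cdot H^{n-k}$. This is nonnegative, because $Q$ is
globally generated.

For the second inequality we may assume $k\ge1$. The preimage $X_k$ of a
general $\P^k$ is smooth and birational to $\P^k$. Put $N=k+r-j-1$. Asymptotic
Riemann--Roch for the nef tautological bundle on $\P(Q|_{X_k})$
(cf.\ \cite[1.4.41]{La}) gives
$$h^0(X_k,S^mQ)=\sigma_k^{(j)}\,m^N/N!+O(m^{N-1}).$$
The same formula holds for $Q_0=\bigoplus_{i>j}\Oc_{\P^k}(a_i)$, with
$h_k(a_{j+1},\dots,a_r)$ in place of $\sigma_k^{(j)}$. The direct image of
$S^mQ|_{X_k}$ on $\P^k$ is torsion-free and has the generic splitting type of
$S^mQ_0$. Lemma \ref{sections} gives $h^0(X_k,S^mQ)\le h^0(S^mQ_0)$, and we
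let $m\to\infty$.

The last inequality follows from
$\sum_kh_k\rho^{-k}=\prod_{i>j}(1-a_i/\rho)^{-1}$.
\end{proof}

\section{Vector Bundles with Small Splitting Type}

Here we prove part (ii) of the Theorem, in the following form.

\begin{prop}\label{small}
Let $E,E'$ be complementary bundles on $\P^n$ with first Chern class $d$, and
let $w\ge\max(1,a_1(E),a_1(E'))$. If $\min(q,n-q)\ge34(w+\sqrt d)$, then
$H^q_*(E)=0$.
\end{prop}

\begin{proof}
For every integer $k$, one of $-k$ and $k+n+1$ is at least $n/2$. By
\eqref{dual} and the symmetry between $E$ and $E'$, it suffices to show that
\begin{equation}\label{goal}
H^q(E(-t))=0\quad\text{for }\ t\ge n/2,\quad 1\le q\le n-34(w+\sqrt d).
\end{equation}

Put $\tau=8w+2\sqrt d$. Apply Lemma \ref{segre} to $E$ and to $E'$, with $j=0$
and $\rho=\tau/4$. Since $(1-x)^{-1}\le\exp(2x)$ on $[0,1/2]$ and
$8d/\tau\le4\sqrt d$, we obtain
\begin{equation}\label{sc}
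s_k(E),\ c_k(E)\ \le\ (\tau/4)^k\exp(4\sqrt d),\qquad0\le k\le n .
\end{equation}

From now on we use only \eqref{sc} and global generation. Adding a trivial
summand, or dividing by a trivial subbundle, changes neither the Chern classes
nor $H^q_*$ for $1\le q\le n-2$. By {\bf A} we may therefore assume that
$\rank E=n+1$. Then $Y=\P(E)$ has dimension $2n$, its tautological class $\xi$
is nef, and $\theta=\xi+\tau H$ is a K\"ahler class. Put
$$c=n+6\sqrt d+2 .$$

I. {\bf The numerical inequality.} We claim that every irreducible subvariety
$W\subseteq Y$ of dimension $p\ge1$ satisfies
\begin{equation}\label{num}
p\,\xi\,\theta^{p-1}\cdot W\le(c-\tfrac12)\,\theta^p\cdot W .
\end{equation}
For $0\le i\le p$ put
$v_i=\binom pi\tau^{p-i}\,\xi^iH^{p-i}\cdot W\ge0$, and let $v=\sum v_i$. Then
$\theta^p\cdot W=v$, and the left side of \eqref{num} is $\sum iv_i$.

For $1\le k\le n$ the following relation holds on $Y$:
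$$\xi^{n+k}=\sum_{l=0}^{n-k}(-1)^l\,s_{(k,1^l)}(E)\,H^{k+l}\xi^{n-l}.$$
For $k=1$ it is the defining relation of the Chern classes. The general case
follows by induction from Pieri's formula
$s_kc_{l+1}=s_{(k+1,1^l)}+s_{(k,1^{l+1})}$. Pieri's formula and {\bf C} also
give $0\le s_{(k,1^l)}\le s_kc_l$. Hence, when $n+k\le p$,
$$v_{n+k}\le\sum_{l=0}^{n-k}\frac{\binom p{n+k}}{\binom p{n-l}}\,
\frac{s_kc_l}{\tau^{k+l}}\;v_{n-l}.$$
Because $p\le2n$,
$$\frac{\binom p{n+k}}{\binom p{n-l}}\le\frac{\binom pn}{\binom p{n-l}}
\le\prod_{u=1}^l\frac{n+u}{n-l+u}\le\prod_{u=1}^l\frac{l+u}{u}\le4^l .$$
Together with \eqref{sc}, this gives
$$v_{n+k}\le4^{-k}\exp(8\sqrt d)\,v\le4^{k_0-k}\,v,
\qquad k_0=\lceil6\sqrt d\,\rceil .$$
Consequently
$$\sum_iiv_i\le\Bigl(n+k_0+\sum_{u\ge1}u\,4^{-u}\Bigr)v
=\bigl(n+k_0+\tfrac49\bigr)v\le(c-\tfrac12)\,v,$$
which is \eqref{num}.

II. {\bf The metric.} Let $\eta=1/(8n)$, and choose a K\"ahler form $\chi$ in
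the class $\xi+\eta\theta$. Since $p\eta\le1/4$, inequality \eqref{num} gives
the hypothesis of {\bf G} with $\delta=1/4$. So $\theta$ contains a K\"ahler
form $\omega$ with $\tr_\omega\chi<c$.

Let $L$ be the line bundle of class $tH-\xi$. The class
$\tau c_1(L)=t\theta-(t+\tau)\xi$ is represented by the form
$$t\omega-(t+\tau)(\chi-\eta\omega).$$
The eigenvalues of $\chi$ with respect to $\omega$ are positive, with sum less
than $c$. So the sum of any $2n-q$ eigenvalues of this form is at least
$$(2n-q)t-(t+\tau)c=(2n-q-c)\,t-\tau c .$$
For $q$ as in \eqref{goal} we have
$2n-q-c=n-q-6\sqrt d-2\ge4\tau$, and in particular $c<2n$. For $t\ge n/2$ the
sum is thus at least $\tau(2n-c)>0$. By {\bf H},
$$H^q(\P^n,E(-t))=H^q(Y,L^{-1})=0 .$$
This proves \eqref{goal}.
\end{proof}

\section{Vector Bundles with Large Splitting Type}

Throughout this section $J$ is a real number and $\tau$ is an integer, with
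\begin{equation}\label{range}
J\ge J_0,\qquad J^{25}/2\le n\le J^{25},\qquad J^6\le\tau\le n/10 .
\end{equation}
Here $J_0$ is a sufficiently large absolute constant. The constants implied by
$O(\cdot)$ are absolute as well. We fix a globally generated bundle $E$ on
$\P^n$, with generic splitting type $(a_1,\dots,a_r)$ and with
$$d=c_1(E)\le J\tau .$$
At most $2J$ of the $a_i$ can be $\ge\tau/2$.

\begin{prop}\label{large}
On a general linear subspace $\Lambda\subset\P^n$ of codimension $\tau$ there
is an exact sequence of vector bundles
$$0\to A\to E|_\Lambda\to Q\to0$$
in which $A$ is a direct sum of line bundles of positive degree, and all
degrees in the generic splitting type of $Q$ are less than $\tau$. Either of
$A$ and $Q$ may be zero.
\end{prop}

The first step is to show that a Grauert--M\"ulich subsheaf at a wide gap has
few singularities.

\begin{lem}\label{subbundle}
Let $j<r$, and assume that $a_j\ge\tau/2$ and $a_j-a_{j+1}\ge J^4$. Then $G_j$
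is a subbundle of $E$ outside a closed set of dimension less than $\tau$.
\end{lem}

\begin{proof}
We have $j\le2J$. Put $e=a_1+\dots+a_j\le d$. The inclusion $G_j\subset E$
defines a nonzero section $\gamma$ of $(\Lambda^jE)(-e)$, which is
decomposable at every point. Where $\gamma\ne0$ it defines a subbundle of $E$,
and this subbundle is $G_j$ because $G_j$ is saturated. Suppose that $\gamma$
vanishes on an irreducible reduced subvariety $Z$ with $\dim Z\ge\tau$. We
derive incompatible lower and upper bounds for a sum of Schur numbers.

I. {\bf A section on $Z$.} Dualizing a presentation of $\Lambda^jE^\vee$, write
$\Lambda^jE$ as the kernel of a map $\varphi$ of split bundles. This
description remains valid on $Z$. Now $\gamma$ is a vector of forms with
$\varphi\gamma=0$. Let $\mu\ge1$ be the least order of a partial derivative
$\partial^\alpha\gamma$ that does not vanish identically on $Z$. By Leibniz'
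rule, $\varphi\,\partial^\alpha\gamma=0$ on $Z$. Thus $\partial^\alpha\gamma$
is a nonzero section of $(\Lambda^jE)(-e-\mu)|_Z$. Multiplying it by a general
form of degree $\mu-1$ gives a nonzero section of $(\Lambda^jE)(-e-1)|_Z$.

II. {\bf The lower bound.} In the rest of the proof $\nu$ denotes a partition
with at most $j$ parts, and $s_\nu=s_\nu(E)$. Let $s_\nu^+$ be the sum of the
$s_\lambda$ over the partitions $\lambda$ with at most $j$ parts that arise
from $\nu$ by adding one box.

On the Grassmann bundle of rank $j$ quotients of $E|_Z$, the class
$c_1(R)-(e+1)H$ is effective by I. For $|\nu|<\tau$, intersect it with
$$s_{(\nu_1+r-j,\dots,\nu_j+r-j)}(R)\,H^{\dim Z-|\nu|-1}.$$
By {\bf C}, {\bf D} and Pieri's formula we get, after dividing by $\deg Z$,
$$s_\nu^+\ge(e+1)\,s_\nu .$$
Let $f^\nu$ be the number of standard tableaux of shape $\nu$, and put
$t_k=\sum_{|\nu|=k}f^\nu s_\nu$. Then $t_0=1$ and
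$t_{k+1}=\sum_{|\nu|=k}f^\nu s_\nu^+$. Hence $t_{k+1}\ge(e+1)t_k$ for
$k<\tau$. Taking $k=\tau-1$ from now on, we find
\begin{equation}\label{lower}
\sum_{|\nu|=k}f^\nu(s_\nu^+-e\,s_\nu)=t_{k+1}-e\,t_k\ge t_k\ge e^k .
\end{equation}

III. {\bf The upper bound.} Let $C_l$ be the column
$(s_{\nu_i-i+l})_{1\le i\le j}$. The Jacobi--Trudi formula reads
$s_\nu=\det(C_1,\dots,C_j)$. The number $s_\nu^+$ is the sum of the $j$
determinants obtained by raising the indices in one row by $1$. This equals
the corresponding sum over the columns, in which only the last term can be
nonzero. Hence
$$s_\nu^+-e\,s_\nu=\det(C_1,\dots,C_{j-1},\,C_{j+1}-e\,C_j).$$

For $l<j$ let $l'$ be the largest break less than $l$, or $0$ if there is none.
Add to each column a combination of the preceding ones, with the coefficients
$g_p$ of Lemma \ref{segre} for $l'$, respectively for $j$. The entry in row $i$
and column $l$ becomes
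$$\sigma^{(l')}_{\nu_i-i+l}\quad(l<j),\qquad\qquad
\sigma^{(j)}_{\nu_i-i+j+1}\quad(l=j).$$
All the lower indices are at most $\tau+j\le n$.

We apply Lemma \ref{segre} to column $l$ with $\rho=\rho_l$, where
$$\rho_l=a_l+j\quad(l<j),\qquad\qquad\rho_j=a_j-J^4+1 .$$
There is no break strictly between $l'$ and $l$, so $a_{l'+1}\le\rho_l-1$.
Also $a_{j+1}\le\rho_j-1$, and $\tau/3\le\rho_l\le2d\le J^{26}$ for all $l$.
Consider the product $\prod(1-a_i/\rho_l)^{-1}$ of that lemma. At most $6J$ of
its factors have $a_i>\rho_l/2$, and each of these is at most $\rho_l$. The
product of the others is at most $\exp(2d/\rho_l)\le\exp(6J)$. So the entry in
row $i$ and column $l$ lies between $0$ and
$\exp(O(J\log J))\,\rho_l^{\nu_i}$.

Expand the determinant, and use $f^\nu\le k!/(\nu_1!\cdots\nu_j!)$ and the
multinomial theorem. This gives
\begin{equation}\label{upper}
\sum_{|\nu|=k}f^\nu(s_\nu^+-e\,s_\nu)\le
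j!\,\exp(O(J^2\log J))\,(\rho_1+\dots+\rho_j)^k .
\end{equation}
Now $\sum\rho_l=e+j(j-1)-J^4+1\le e-J^4/2$. Since $e\le J\tau$ and $k=\tau-1$,
$$(\rho_1+\dots+\rho_j)^k\le e^k\exp(-J^3/4).$$
For large $J$, \eqref{upper} therefore contradicts \eqref{lower}.
\end{proof}

The next lemma deals with the graded pieces of the resulting filtration. Its
first step adapts the sector argument for multiply positive sequences
(cf.\ \cite{Sch}, and \cite{HS} for rank $2$). Its second step follows
\cite{EF} and Mumford's regularity argument.

\begin{lem}\label{pieces}
Let $W$ be an ample bundle of rank $b\le2J$ on $\P^m$, where $m\ge n/2$. If
$c_1(W)\le J^2m$ and $a_1(W)-a_b(W)\le2J^5$, then $W$ splits.
\end{lem}

\begin{proof}
I. {\bf The Chern roots are almost real.} Let $x_1,\dots,x_b\in\mathbb C$ be
the roots of $x^b-c_1x^{b-1}+\dots+(-1)^bc_b$, where $c_i=c_i(W)$. By {\bf C}
we have $0<c_i\le c_1^i$, so $|x_i|\le2c_1$.

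Consider the linear recurrence with this characteristic polynomial, and put
$h_k=h_k(x_1,\dots,x_b)$. The sequences $(h_{k-i})_{k\ge0}$, $0\le i<b$, form
a basis of its real solutions. For integers $m/b\ge k_1>\dots>k_b\ge0$,
$$\det(h_{k_l-b+i})_{1\le l,i\le b}=s_\lambda(W),\qquad\lambda_l=k_l-b+l .$$
This is positive by {\bf C}, because $|\lambda|\le m$. By Cramer's rule, the
values of any solution at $b+1$ integers of $[0,m/b]$ satisfy a linear
relation whose coefficients alternate strictly in sign. So the values
themselves cannot alternate strictly in sign.

Let $x$ be a root with argument $\phi\in(0,\pi)$. The solution
$\operatorname{Re}(x^k)$ has sign $(-1)^l$ at an integer $k$ nearest to
$l\pi/\phi$, for $l=0,\dots,b$. Hence $b\pi/\phi+1/2>m/b$, and
$\phi\le2\pi b^2/m$. It follows that
$$|\operatorname{Im}x_i|\le4\pi b^2c_1/m=O(J^4)\quad\text{for all }i .$$

II. {\bf Restriction to a plane.} Let $F$ be the restriction of
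$W\otimes W^\vee$ to a general plane, and let $F_0$ be the split bundle with
the same generic splitting type. By Riemann--Roch,
$\chi(F_0(k))-\chi(F(k))$ is independent of $k$ and equals
$$D=\frac12\sum_{i,l}\Bigl(\bigl(a_i(W)-a_l(W)\bigr)^2-(x_i-x_l)^2\Bigr).$$
Lemma \ref{sections} and Serre duality give $h^i(F(k))\le h^i(F_0(k))$ for
$i=0,2$. Therefore $0\le h^1(F(k))\le D$ for all $k$. By I and the hypothesis
on the splitting type, $D=O(J^{12})$.

Let $\ell$ be a general line and $k\ge2J^5$. Then $F(k)|_\ell$ is globally
generated, so $H^1(F(k-1))\to H^1(F(k))$ is surjective. If this map is
bijective, then $H^0(F(k))\to H^0(F(k)|_\ell)$ is surjective. The latter
property passes to all larger $k$. All subsequent maps on $H^1$ are then
bijective, which forces $H^1(F(k-1))=0$.

Thus $h^1(F(k))$ decreases strictly in this range until it vanishes, and
$H^1(F(k))=0$ for $k\ge2J^5+D$. Since $F$ is self-dual,
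$$\sum_{i>0}h^1(F(-i))=\sum_{i>0}h^1(F(i-3))\le D\,(2J^5+D+3)=O(J^{24}).$$
As $m\ge J^{25}/4$, this is less than $m-2$ for large $J$. By {\bf F}, $W$
splits.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Put $a_{r+1}=0$ and $j_0=0$. Let $j_1<\dots<j_p$ be all the indices $j\le r$
with $a_j\ge\tau/2$ and $a_j-a_{j+1}\ge J^4$. Then $a_{j_p+1}<\tau$. Otherwise
the $a_i$ would drop from at least $\tau$ to less than $\tau/2$ in at most
$2J$ steps, each smaller than $J^4$, whereas $\tau\ge J^6$.

By Lemma \ref{subbundle}, the sheaves $G_{j_i}$ restrict to subbundles
$A_i\subset E|_\Lambda$ for general $\Lambda$. The bundle $B_i=A_i/A_{i-1}$
has rank at most $2J$. The degrees in its generic splitting type are positive
and differ by at most $2J^5$.

Moreover $B_i$ is a subbundle of $T=(E|_\Lambda)/A_{i-1}$, which is globally
generated and has $c_1(T)\le d$. The bundle $T^\vee\otimes\det T$ is an
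exterior power of $T$, so $T^\vee(d)$ and its quotient $B_i^\vee(d)$ are
globally generated. Hence $B_i^\vee(d+1)$ is ample, with first Chern class at
most $2J(d+1)\le J^2\dim\Lambda$.

By Lemma \ref{pieces} each $B_i$ splits, and so does their iterated extension
$A=A_p$. The quotient $Q=(E|_\Lambda)/A$ has generic splitting type
$(a_{j_p+1},\dots,a_r)$.
\end{proof}

\section{Vector Bundles with Arbitrary Splitting Type}

As in the last section of \cite{AM}, we return from a linear subspace to
$\P^n$ by the hyperplane sequence.

\begin{lem}\label{lift}
Let $E$ be a vector bundle on $\P^n$, let $\Lambda$ be a linear subspace, and
let $q<\dim\Lambda$. If $H^q_*(E|_\Lambda)=0$, then $H^q_*(E)=0$.
\end{lem}

\begin{proof}
By induction we may take $\Lambda$ to be a hyperplane. Then all the maps
$H^q(E(k-1))\to H^q(E(k))$ are surjective, and these groups vanish for
$k\ll0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
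Part (ii) is Proposition \ref{small}. For the other parts put $J=n^{1/25}$,
$d=c_1(E)$ and $\kappa=\min(1/400,\,1/J_0)$.

(i) Put $\tau=\lfloor\bar q/100\rfloor$. If $J<J_0$, then
$J\bar q\le J_0n/2$. If $\tau<J^6$, then $J\bar q\le200J^7\le200n$. In both
cases the bound $d>n/2$ of {\bf B} suffices.

In the remaining case \eqref{range} holds, both for $n$ and for $n-\tau$ in
place of $n$. Since $\tau\ge\bar q/200$, it is enough to prove that
$d>J\tau$. Suppose that $d\le J\tau$.

Proposition \ref{large} gives, on a general subspace $\Lambda_1$ of
codimension $\tau$, an exact sequence
$$0\to A\to E|_{\Lambda_1}\to Q\to0 .$$
Choose a complementary bundle $Q'$ of $Q$, so that
$0\to Q^\vee\to V\otimes\Oc\to Q'\to0$ is exact. As $c_1(Q')=c_1(Q)\le d$, the
same proposition applies to $Q'$. On a general $\Lambda_2\subset\Lambda_1$ of
codimension $\tau$ it gives
$$0\to B\to Q'|_{\Lambda_2}\to F'\to0 .$$
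Let $F$ be the dual of the kernel of the composite map
$V\otimes\Oc_{\Lambda_2}\to F'$. Then $F$ and $F'$ are complementary, and
there is an exact sequence
$$0\to B^\vee\to F\to Q|_{\Lambda_2}\to0 .$$
The summands of $B^\vee$ have negative degree. So all degrees in the generic
splitting types of both $F$ and $F'$ are less than $\tau$. Moreover
$c_1(F)\le J\tau\le\tau^2$ and
$$\min(q,\dim\Lambda_2-q)\ge98\tau\ge34\bigl(\tau+\sqrt{c_1(F)}\,\bigr).$$
Proposition \ref{small} gives $H^q_*(F)=0$. Since $A$ and $B$ split and
$1\le q\le\dim\Lambda_2-2$,
$$H^q_*(E|_{\Lambda_2})\cong H^q_*(Q|_{\Lambda_2})\cong H^q_*(F)=0 .$$
By Lemma \ref{lift}, $H^q_*(E)=0$, contrary to the hypothesis.

(iii) We may assume $E\ne0$, so that $J\ge1/\kappa\ge J_0$. Then \eqref{range}
holds with $\tau=\lfloor n/10\rfloor$, and
$c_1(E(\tau))\le\kappa J(n+\tau)\le J\tau$. Apply Proposition \ref{large} to
$E(\tau)$. All degrees in its generic splitting type are at least $\tau$, so
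$Q=0$. Thus $E|_\Lambda$ splits, and so does $E$ by Horrocks' theorem.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $M$ be the module and sheafify its resolution. Let $E_i$ be the image of
$F_{i+1}\to F_i$. The $E_i$ are vector bundles, and $H^q_*(E_q)\cong M\ne0$.
Let $k$ be the largest degree of a generator of $F_q$, $F_{q+1}$ or $F_{q+2}$,
and put $E=E_q(k)$.

The bundle $E$ is a quotient of $F_{q+1}(k)$ and a subbundle of $F_q(k)$. So
it is globally generated, with $a_1(E)\le w$ and $c_1(E)\le w\rank E$. Take
$V=H^0(F_{q+1}(k))$. The kernel $E'^\vee$ of $V\otimes\Oc\to E$ is an
extension of the globally generated bundle $E_{q+1}(k)$ by the kernel of
$V\otimes\Oc\to F_{q+1}(k)$. On a line, the latter has only the degrees $0$
and $-1$. Hence $a_1(E')\le1$.

Part (ii) of the Theorem now gives $\bar q<34w+34\sqrt{w\rank E}$. As
$34w\le\bar q/2$, we obtain $\rank E>\bar q^{\,2}/(68^2w)$.
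\end{proof}

\end{document}
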